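\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}
\newtheorem{proposition}{Proposition}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{remark}{Remark}
\newcommand{\bproof}{\noindent{\it Proof: }}
\newcommand{\eproof}{\ q.~e.~d. \vspace{0.2in}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Ric}{\mathrm{Ric}}
\newcommand{\p}{\partial}

\begin{document}
\title{Compact complex manifolds with holomorphic\\
Riemannian metrics which are not locally homogeneous}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that in every complex dimension $n\geq 5$ there is a compact complex manifold with a holomorphic Riemannian metric which is not locally homogeneous on any open set. This disproves a conjecture of Biswas and Dumitrescu. The examples are built on torus bundles over which an ample line bundle becomes flat. We show that the metric can be Ricci-flat with arbitrarily large cohomogeneity, and that every principally polarized abelian variety occurs as the space of orbits of the local Killing fields. We also give a counterexample in dimension six on a balanced manifold.
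\end{abstract}

\section{Introduction}

A holomorphic Riemannian metric on a complex manifold is a holomorphic field of nondegenerate complex quadratic forms on its holomorphic tangent bundle. It has a holomorphic Levi-Civita connection and a holomorphic curvature tensor. The metric is locally homogeneous if its local holomorphic Killing fields span the tangent space at every point. On a compact connected manifold, every scalar obtained by contracting the curvature and its covariant derivatives is constant. This suggests that compactness alone might force local homogeneity.

It does so in many cases. On a compact K\"ahler manifold every such metric is flat, by Inoue, Kobayashi and Ochiai \cite{IKO}. In dimension two the curvature is a single function, hence constant. In dimension three there are non-trivial examples due to Ghys \cite{Gh}. Dumitrescu \cite{D1} proved that every holomorphic Riemannian metric on a compact threefold is locally homogeneous, and this is the starting point of the classification in \cite{DZ}. In arbitrary dimension, Biswas and Dumitrescu proved local homogeneity when the tangent bundle is polystable for a Gauduchon metric \cite{BD1}. They also showed that the fundamental group is always infinite \cite{BD2}. They conjectured that {\it every holomorphic Riemannian metric on a compact complex manifold is locally homogeneous}; see the open problems in \cite{BD3}. To our knowledge no counterexample was known in any dimension.

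We show that the conjecture fails in all dimensions $n\geq 5$. The failure is not confined to a small set: in our main examples no open subset is locally homogeneous. It persists for Ricci-flat metrics, where the orbits of the local Killing fields can have any codimension. It also occurs on balanced manifolds. We do not settle the case $n=4$.

The idea comes from Grantcharov's work \cite{Gr} on compact complex homogeneous spaces with vanishing first Chern class. There the first Chern class of a flag manifold is killed by passing to a torus bundle whose characteristic classes generate it. The complex structure of the fibre remains a free parameter, which is adjusted afterwards, and the bundle is combined with a complex parallelizable manifold. We apply these steps to an ample class on an abelian variety. On the torus bundle the ample line bundle becomes flat, while its sections keep their zeros. We adjust the fibre so that the holonomy of this flat bundle is a quadratic unit. The bundle can then be made a summand of the tangent bundle of a compact manifold, and theta functions become coefficients of a metric.

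The closest earlier examples we know are Dumitrescu's non-homogeneous holomorphic affine connections on elliptic surfaces over curves of genus at least two \cite{D2}. They too are perturbations of a flat structure by a tensor with zeros, but those surfaces carry no holomorphic Riemannian metric. We also use three classical devices: Nakamura's suspension of a hyperbolic automorphism of a torus \cite{Na}, the local form of Brinkmann's wave metrics \cite{Br}, and the Patterson--Walker metric on a cotangent bundle \cite{PW}.

Section 2 describes the torus bundles. Section 3 gives the general construction of the metrics and their curvature. The main result is proved in Section 4, and the Ricci-flat examples are in Section 5. In Section 6 we use compact quotients of $SL(2,\C)$ to obtain a balanced example. The last section discusses dimension four.

\section{Torus bundles on which an ample line bundle is flat}

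\subsection{Theta functions}

Let $\Pi$ be a symmetric $d\times d$ matrix with positive definite imaginary part, and let
$$A=\C^d/(\Z^d+\Pi\Z^d)$$
be the corresponding principally polarized abelian variety. Fix an integer $m\geq1$ and put $\kappa=2\pi i m$. A dot denotes the standard bilinear product. A {\it theta function of level $m$} is an entire function on $\C^d$ such that
\begin{equation}\label{theta}
\theta(z+a+\Pi c)=\exp\big(-\kappa(c\cdot z+\tfrac12\, c\cdot\Pi c)\big)\,\theta(z),\qquad a,c\in\Z^d .
\end{equation}
These functions are the sections of an ample line bundle on $A$, and they form a vector space of dimension $m^d$ \cite{Mu}. For $d=1$ a non-zero $\theta$ has $m$ zeros on $A$, counted with multiplicity.

For $\theta\neq0$ let $\varphi=\theta^{-1}(\p\theta/\p z_1,\dots,\p\theta/\p z_d)$. From (\ref{theta}) we get
\begin{equation}\label{phi}
\varphi(z+a+\Pi c)=\varphi(z)-\kappa c .
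\end{equation}

\begin{lemma}\label{noaffine}
Let $V:\C^d\to\C^d$ be an affine map. If $V(z)\cdot\varphi(z)$ is an affine function of $z$, then $V=0$.
\end{lemma}

\bproof
Suppose first that $V=w$ is constant. The affine function $w\cdot\varphi$ is $\Z^d$-periodic, hence constant. By (\ref{phi}) we have $w\cdot c=0$ for all $c\in\Z^d$, so $w=0$.

In general write $V(z)=Bz+b$. Comparing the values of $V\cdot\varphi$ at $z+a$ and at $z$, for $a\in\Z^d$, shows that $Ba\cdot\varphi$ is constant. Hence $Ba=0$ for all $a$. So $V$ is constant and the first case applies.
\eproof

\subsection{The bundle and the choice of its fibre}

Let $\tau$ be in the upper half plane. Denote by $\Delta$ the set of affine maps of $\C^d\times\C$ given by
\begin{equation}\label{delta}
\delta(z,t)=\big(z+a+\Pi c,\ t+c\cdot z+\tfrac12\, c\cdot\Pi c+j+k\tau\big),
\end{equation}
where $a,c\in\Z^d$ and $j,k\in\Z$. In a composition $\delta_1\circ\delta_2$ the parameters $a,c,k$ add, and $j=j_1+j_2+c_1\cdot a_2$. So $\Delta$ is a group and $k:\Delta\to\Z$ is a homomorphism. The quotient
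$$N=\C^{d+1}/\Delta$$
is a principal bundle over $A$ with fibre $\C/(\Z+\tau\Z)$. For $d=1$ it is a primary Kodaira surface.

Let $(Y^{rs})$ be the inverse of $\mathrm{Im}\,\Pi$. The form $\vartheta=dt-\sum Y^{rs}\,\mathrm{Im}(z_r)\,dz_s$ is a connection form on $N$, and
\begin{equation}\label{exact}
d\vartheta=\frac i2\sum Y^{rs}dz_r\wedge d\bar z_s .
\end{equation}
Thus the class of the polarization is a characteristic class of the bundle, and it vanishes on $N$. This holds for every $\tau$, so we are free to choose $\tau$. We set
$$
\varepsilon=\frac{3+\sqrt5}{2},\qquad \tau=\frac{i\log\varepsilon}{\pi m},\qquad \chi(\delta)=\varepsilon^{k(\delta)} .
$$

\begin{proposition}\label{flat}
For every theta function $\theta$ of level $m$, the function
\begin{equation}\label{H}
H(z,t)=\theta(z)\,e^{\kappa t}
\end{equation}
satisfies $H\circ\delta=\chi(\delta)^{-2}H$ for all $\delta\in\Delta$.
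\end{proposition}

\bproof
By (\ref{theta}) and (\ref{delta}) we have $H\circ\delta=e^{\kappa(j+k\tau)}H$. Now $e^{\kappa}=1$ and $e^{\kappa\tau}=\varepsilon^{-2}$.
\eproof

In other words, the theta functions become sections of a flat line bundle on $N$ whose holonomy consists of powers of the unit $\varepsilon$.

\section{Holomorphic metrics on suspensions}

\subsection{The construction}

The numbers $\varepsilon^{\pm1}$ are the eigenvalues of $\left(\begin{smallmatrix}2&1\\1&1\end{smallmatrix}\right)$. So there is a lattice $\Lambda_0\subset\R^2$ preserved by the map $(u,v)\mapsto(\varepsilon u,\varepsilon^{-1}v)$. The lattice $\Lambda=\Lambda_0+i\Lambda_0\subset\C^2$ is preserved by the same map.

We write $\alpha\beta=\frac12(\alpha\otimes\beta+\beta\otimes\alpha)$ for the symmetric product of 1-forms.

\begin{proposition}\label{susp}
Let $W$ be a complex vector space with a constant holomorphic Riemannian metric $h$. Let $\Gamma$ act on $W$ freely, properly discontinuously and cocompactly, by affine isometries of determinant one. Suppose that $\chi:\Gamma\to\varepsilon^{\Z}$ is a character and that $H$ is a holomorphic function on $W$ with $H\circ\gamma=\chi(\gamma)^{-2}H$ for all $\gamma\in\Gamma$. Let $\Gamma$ act on $W\times\C^2/\Lambda$ by
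$$\gamma(w,u,v)=(\gamma w,\ \chi(\gamma)u,\ \chi(\gamma)^{-1}v).$$
Then the quotient $X$ is a compact complex manifold with trivial canonical bundle, and
\begin{equation}\label{metric}
g=h+2\,du\,dv+H\,du^2
\end{equation}
is a holomorphic Riemannian metric on $X$.
\end{proposition}

\bproof
The quotient is a holomorphic bundle over $W/\Gamma$ with fibre $\C^2/\Lambda$, so it is a compact manifold. The constant holomorphic volume form is invariant, and so is each of the three terms in (\ref{metric}). The determinant of $g$ equals $-\det h$, whatever the value of $H$. Hence $g$ is nondegenerate everywhere.
\eproof

\subsection{The curvature}

Let $w^a$ be linear coordinates on $W$, and let subscripts on $H$ denote partial derivatives. We use the convention $R(Y_1,Y_2,Y_3,Y_4)=g(R(Y_1,Y_2)Y_4,Y_3)$.

\begin{lemma}\label{curv}
The Levi-Civita connection of the metric (\ref{metric}) satisfies
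$$
\nabla du=0,\qquad \nabla dw^a=\tfrac12\sum_b h^{ab}H_b\,du^2 .
$$
Its curvature and Ricci tensors are
$$
R=-\tfrac12\sum_{a,b} H_{ab}\,(dw^a\wedge du)\otimes(dw^b\wedge du),\qquad
\Ric=-\tfrac12\sum_{a,b} h^{ab}H_{ab}\,du^2 .
$$
\end{lemma}

\bproof
By the Koszul formula, the only covariant derivatives of coordinate fields that can be non-zero are
$$
\nabla_{\p_u}\p_u=-\tfrac12\sum h^{ab}H_b\,\p_a,\qquad
\nabla_{\p_a}\p_u=\nabla_{\p_u}\p_a=\tfrac12H_a\,\p_v .
$$
This gives the first two formulas. It also gives $R(\p_a,\p_b)=0$, $R(\p_v,\cdot)=0$ and
$$
R(\p_a,\p_u)\p_u=-\tfrac12\sum h^{bc}H_{ac}\,\p_b,\qquad R(\p_a,\p_u)\p_b=\tfrac12H_{ab}\,\p_v .
$$
The remaining formulas follow.
\eproof

To use Proposition \ref{susp} with the function (\ref{H}), we need a flat metric invariant under the shears $t\mapsto t+c\cdot z$. The space $\C^{d+1}$ itself has none. In the next two sections we enlarge it in two different ways.

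\section{Counterexamples in dimension at least five}

The following is our main result.

\begin{theorem}\label{main}
Let $n\geq5$ and let $E$ be an elliptic curve. There is a compact connected complex manifold $X$ of dimension $n$ with trivial canonical bundle, a holomorphic submersion $\pi:X\to E$, and a holomorphic Riemannian metric $g$ on $X$ with the following properties.

i) The Ricci tensor vanishes along some fibre of $\pi$, but not identically.

ii) At every point, the values of the local Killing fields form exactly the tangent space of the fibre of $\pi$.

In particular no non-empty open subset of $(X,g)$ is locally homogeneous. The metric can be chosen arbitrarily close to a flat one.
\end{theorem}

\bproof
We take $d=1$ and $\Pi=\sigma$, where $E=\C/(\Z+\sigma\Z)$. We treat $n=5$ first.

On $W=\C^3$, with coordinates $(z,t,y)$, let $h=2\,dz\,dy+dt^2$. Consider the affine map
$$
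\gamma_0(z,t,y)=\big(z+\sigma,\ t+z+\tfrac{\sigma}{2},\ y-t-\tfrac z2\big).
$$
It has determinant one. It is an isometry, because
$$2\,dz\,(dy-dt-\tfrac12dz)+(dt+dz)^2=2\,dz\,dy+dt^2 .$$
Consider also the group of translations
$$
L=\Z\times(\Z+\tau\Z)\times(\tfrac12\Z+\tau\Z).
$$
The linear part of $\gamma_0$ is $(a,b,e)\mapsto(a,\,b+a,\,e-b-\frac a2)$, which preserves $L$. So $L$ and $\gamma_0$ generate a group $\Gamma=L\rtimes\Z$.

The group $L$ acts as a cocompact lattice on each real hyperplane $\mathrm{Im}\,z=\mathrm{const}$, and $\gamma_0$ increases $\mathrm{Im}\,z$ by $\mathrm{Im}\,\sigma>0$. Hence $\Gamma$ acts freely, properly discontinuously and cocompactly. Forgetting $y$ gives a homomorphism $\Gamma\to\Delta$, and we pull back $\chi$ by it.

Let $\theta\neq0$ be a theta function of level $m$ and let $H=\theta(z)e^{\kappa t}$. Propositions \ref{flat} and \ref{susp} give a compact manifold $X$ of dimension five with the metric
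\begin{equation}\label{five}
g=2\,dz\,dy+dt^2+2\,du\,dv+\theta(z)e^{\kappa t}\,du^2 .
\end{equation}
The map $\pi$ is induced by $z$. Replacing $\theta$ by $s\theta$ and letting $s\to0$ gives a flat limit.

Since $H$ does not depend on $y$, Lemma \ref{curv} gives
$$
\Ric=-\tfrac12\kappa^2H\,du^2,\qquad \nabla dz=0,\qquad \nabla dt=\tfrac12\kappa H\,du^2 .
$$
The Ricci tensor vanishes exactly over the zeros of $\theta$. This proves $i)$, which already shows that $g$ is not locally homogeneous.

To prove $ii)$ we construct a non-constant local invariant. Where $\theta\neq0$, there is a unique 1-form $\omega$ with $\nabla\Ric=\omega\otimes\Ric$, namely
$$\omega=dH/H=\varphi\,dz+\kappa\,dt .$$
Its covariant derivative is $\nabla\omega=\varphi'\,dz^2+\frac12\kappa^2H\,du^2$. Therefore the tensors
$$
Q=\nabla\omega+\Ric=\varphi'\,dz^{\otimes2},\qquad \nabla Q=\varphi''\,dz^{\otimes3}
$$
are determined by the metric. So is the function $I$ defined by
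$$\nabla Q\otimes\nabla Q=I\;Q\otimes Q\otimes Q,\qquad\mbox{that is,}\qquad I=\frac{(\varphi'')^2}{(\varphi')^3}.$$

By (\ref{phi}), $\varphi'$ is an elliptic function. It has double poles at the zeros of $\theta$, so it is non-constant and has a zero. At a zero of $\varphi'$ of order $l$, the function $I$ has a pole of order $l+2$. Hence $I$ is a non-constant meromorphic function of $z$.

A local Killing field $K$ satisfies $0=K(I)=I'(z)\,K(z)$ on a dense open subset of its domain. Thus $K(z)=0$, and $K$ is tangent to the fibres. Conversely, the fields
\begin{equation}\label{killing}
\p_y,\qquad \p_u,\qquad \p_v,\qquad \p_t-\tfrac{\kappa}{2}(u\p_u-v\p_v)
\end{equation}
preserve (\ref{five}) and span the tangent space of the fibre at every point. This proves $ii)$.

For $n>5$, take the product with a flat complex torus of dimension $n-5$. The formulas for $\Ric$, $\omega$, $Q$ and $I$ do not change, and the translations of the new factor are added to (\ref{killing}).
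\eproof

\begin{remark}\rm
The invariant $I$ is meromorphic and not holomorphic. This is why its non-constancy is compatible with the compactness of $X$.
\end{remark}

\section{Ricci-flat metrics of arbitrary cohomogeneity}

We now enlarge $\C^{d+1}$ by passing to its cotangent bundle. This costs one more dimension when $d=1$, but it works for every $d$ and gives Ricci-flat metrics.

\begin{theorem}\label{ricciflat}
Let $A$ be a principally polarized abelian variety of dimension $d\geq1$, and let $m\geq1$. There is a compact connected complex manifold $X$ of dimension $2d+4$ with trivial canonical bundle, a holomorphic submersion $\pi:X\to A$, and a family of Ricci-flat holomorphic Riemannian metrics $g_\theta$ on $X$, parametrized by the theta functions of level $m$, with the following properties.

i) The metric $g_0$ is flat.

ii) For every $\theta\neq0$ and at every point, the values of the local Killing fields of $g_\theta$ form exactly the tangent space of the fibre of $\pi$.
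\end{theorem}

Write $x=(z,t)\in\C^{d+1}$. Let $W=\C^{d+1}\times\C^{d+1}$, with coordinates $(x,\xi)$ and metric $h=2\,dx\cdot d\xi$. The linear part $\ell(\delta)$ of an element $\delta\in\Delta$ is a unipotent integer matrix. We let $\Delta$ act on $W$ by
$$\delta(x,\xi)=\big(\delta x,\ {}^t\ell(\delta)^{-1}\xi\big).$$
This action preserves $h$ and normalizes the translations of $\xi$ by $\Z[i]^{d+1}$. The group $\Gamma=\Z[i]^{d+1}\rtimes\Delta$ acts freely and properly discontinuously, and $W/\Gamma$ is a torus bundle over $N$. Propositions \ref{flat} and \ref{susp} give a compact manifold $X$ with the metrics
\begin{equation}\label{rf}
g_\theta=2\,dx\cdot d\xi+2\,du\,dv+H(x)\,du^2,\qquad H=\theta(z)e^{\kappa t}.
\end{equation}

The function $H$ does not depend on $\xi$. By Lemma \ref{curv}, the metric $g_\theta$ is Ricci-flat, the forms $dx^i$ and $du$ are parallel, and
\begin{equation}\label{R}
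R=-\tfrac12\sum_{i,j}H_{ij}\,(dx^i\wedge du)\otimes(dx^j\wedge du).
\end{equation}
To determine the Killing fields we need two lemmas. In both of them $\theta\neq0$.

\begin{lemma}\label{vertical}
Let $V$ be an affine vector field on $\C^{d+1}$ and let $\lambda\in\C$. If $VH+\lambda H$ is an affine function, then $V$ is a multiple of $\p_t$ by a function.
\end{lemma}

\bproof
Write
$$V=(V_0(z)+tV_1)\cdot\p_z+(f_0(z)+tf_1)\,\p_t,$$
where $V_0$ and $f_0$ are affine in $z$, and $V_1$ and $f_1$ are constant. Then
$$
VH+\lambda H=\theta e^{\kappa t}\big[(V_0\cdot\varphi+\kappa f_0+\lambda)+t\,(V_1\cdot\varphi+\kappa f_1)\big].
$$
The functions $1,t,e^{\kappa t},te^{\kappa t}$ are linearly independent, so both expressions in round brackets vanish. By Lemma \ref{noaffine}, $V_0=0$ and $V_1=0$.
\eproof

\begin{lemma}\label{affine}
Let $K$ be a Killing field of $g_\theta$ on a small connected coordinate neighbourhood. Then $K(u)$ is an affine function of $u$, and each $K(x^i)$ is an affine function of $(x,u)$.
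\end{lemma}

\bproof
At a point $p$, consider the 2-forms obtained from $R,\nabla R,\nabla^2R,\dots$ by inserting vectors in all arguments but the last two. Let $\mathcal H_p$ be their span. Since $dx^i$ and $du$ are parallel, (\ref{R}) shows that $\mathcal H_p$ is spanned by the forms
$$d(\p^\alpha H)_p\wedge du,\qquad |\alpha|\geq1 .$$

We claim that $\mathcal H_p$ is the span of all the forms $dx^i\wedge du$. Otherwise there is a non-zero constant field $V$ on $\C^{d+1}$ such that all derivatives of $VH$ of positive order vanish at $x(p)$. Then $VH$ is constant. By Lemma \ref{vertical}, $V=f\p_t$ with $f$ a constant. But $f\kappa H$ is constant only for $f=0$, which proves the claim.

As $d+1\geq2$, the line $\C\,du$ consists of the covectors whose wedge product with all of $\mathcal H_p$ is zero. The span $\mathcal W$ of $du$ and the $dx^i$ is the smallest subspace with $\mathcal H_p\subset\Lambda^2\mathcal W$. So the flow of $K$ preserves the subbundles $\C\,du$ and $\mathcal W$. It also takes parallel forms to parallel forms.

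Hence $d(K(u))=\mathcal L_K\,du$ is a constant multiple of $du$. Likewise $d(K(x^i))=\mathcal L_K\,dx^i$ is a combination of $du$ and the $dx^j$ with constant coefficients.
\eproof

\noindent{\it Proof of Theorem \ref{ricciflat}:}
Statement $i)$ follows from (\ref{R}). Let $\theta\neq0$ and let $K$ be a local Killing field. By Lemma \ref{affine},
$$K(u)=\mu u+\mu_0,\qquad K(x)=Bx+b+u\,b',$$
with constant $\mu,\mu_0,B,b,b'$. For fixed $u$, let $V_u$ be the affine vector field $Bx+b+ub'$ on $\C^{d+1}$. We have
$$\mathcal L_K(dx^i\wedge du)=\sum_j B^i_j\,dx^j\wedge du+\mu\,dx^i\wedge du .$$
So by (\ref{R}) the equation $\mathcal L_KR=0$ reads
$$
V_u(H_{ij})+\sum_k\big(B^k_iH_{kj}+B^k_jH_{ik}\big)+2\mu H_{ij}=0 .
$$
The left side is $\p_i\p_j(V_uH+2\mu H)$. Thus the entire function $V_uH+2\mu H$ is affine on an open set, hence everywhere. By Lemma \ref{vertical}, $V_u$ has no $z$-component. This holds for all $u$ in the neighbourhood, so $K$ is tangent to the fibres of $\pi$.

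Conversely, the fields $\p_{\xi_i}$, $\p_u$, $\p_v$ and $\p_t-\frac\kappa2(u\p_u-v\p_v)$ preserve (\ref{rf}). They span the tangent space of the fibre at every point.
\eproof

\section{Bundles of complex parallelizable manifolds and a balanced example}

A Hermitian metric is balanced if its fundamental form is coclosed. The manifolds of Sections 4 and 5 admit no balanced metric, because (\ref{exact}) pulls back to a non-zero exact semipositive $(1,1)$-form on them. One might therefore hope that the conjecture survives for balanced manifolds. We show that it does not.

We use two known facts.

$a)$ A compact complex parallelizable manifold is balanced \cite{AG}; see also Section 4 of \cite{Gr}.

$b)$ Suppose that a compact connected complex manifold has a holomorphic submersion onto a curve, with connected balanced fibres whose real homology class is non-zero. Then it is balanced. This is a special case of Theorem 5.5 in \cite{Mi}.

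\begin{theorem}\label{balanced}
There is a compact balanced manifold of complex dimension six, with trivial canonical bundle, which carries a holomorphic Riemannian metric that is not locally homogeneous.
\end{theorem}

\bproof
Let $G=SL(2,\C)$ and let $\Gamma_0\subset G$ be a cocompact lattice. Let $e_0=\mathrm{diag}(1,-1)$, $e_+$, $e_-$ be the standard basis of the Lie algebra, so that
$$[e_0,e_\pm]=\pm2e_\pm,\qquad [e_+,e_-]=e_0 .$$
The dual left-invariant forms $\omega^0,\omega^+,\omega^-$ descend to $\Gamma_0\backslash G$. Let $T$ be the complex torus with coordinates $(p,r)$ and lattice $\Z[i]\times(2\pi i)^{-1}\Z[i]$. Put
$$
\lambda(z)=e^{2\pi i(z+\sigma/2)},\qquad D(z)=\mathrm{diag}(\lambda(z),\lambda(z)^{-1}),\qquad \mathrm{Im}\,\sigma>0 .
$$
Define $X$ as the quotient of $\C\times(\Gamma_0\backslash G)\times T$ by the two commuting maps
$$
(z,q,p,r)\mapsto(z+1,q,p,r),\qquad (z,q,p,r)\mapsto(z+\sigma,\ qD(z),\ p-2\pi i r,\ r).
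$$

This is a holomorphic bundle over $E=\C/(\Z+\sigma\Z)$ with parallelizable fibre $(\Gamma_0\backslash G)\times T$. Since $G$ is simply connected, the principal $G$-bundle over $E$ defined by $D$ has a continuous section. Together with $p=r=0$ it gives a continuous section of $X\to E$. So the class of the fibre is non-zero, and $X$ is balanced by $a)$ and $b)$.

The second map pulls back the invariant forms as follows:
$$
\omega^0\mapsto\omega^0+2\pi i\,dz,\qquad \omega^+\mapsto\lambda^{-2}\omega^+,\qquad \omega^-\mapsto\lambda^{2}\omega^- .
$$
Hence $dz\wedge\omega^0\wedge\omega^+\wedge\omega^-\wedge dp\wedge dr$ trivializes the canonical bundle of $X$. Let $\theta\neq0$ be a theta function of level $4$, so that $\theta(z+\sigma)=\lambda(z)^{-4}\theta(z)$. Then
$$
g=2\,dz\,dp+g_z,\qquad g_z=2\,\omega^0dr+2\,\omega^+\omega^-+\theta(z)\,(\omega^-)^2,
$$
is invariant under both maps and nondegenerate. It defines a holomorphic Riemannian metric on $X$.

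We now compute the rank of the tensor $S=\Ric+2g$. For fixed $z$, the form $g_z$ is a left-invariant metric on the unimodular group $M=G\times\C$, where $r$ is the coordinate on $\C$. The field $\p_p$ is a Killing field dual to the closed form $dz$, so it is parallel. For vector fields on $M$, the Koszul formula shows that the Levi-Civita connections of $g$ and $g_z$ differ by a multiple of $\p_p$. It follows that $\Ric(\p_p,\cdot)=0$ and that the restriction of $\Ric$ to $TM$ is the Ricci tensor of $g_z$. In particular $S(\p_p,\cdot)=2\,dz$, and therefore
$$\mathrm{rank}\,S=2+\mathrm{rank}\,(S|_{TM}).$$

The Ricci tensor of a left-invariant metric on a unimodular group is given by the algebraic formula of \cite{Be}, Corollary 7.38:
\begin{eqnarray*}
\Ric(U,U')&=&-\tfrac12\mathcal B(U,U')-\tfrac12\sum_i g_z([U,f_i],[U',f^i])\\
&&+\tfrac14\sum_{i,j}g_z([f_i,f_j],U)\,g_z([f^i,f^j],U').
\end{eqnarray*}
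Here $(f_i)$ and $(f^i)$ are $g_z$-dual bases, and $\mathcal B=8(\omega^0)^2+8\,\omega^+\omega^-$ is the Killing form. We use the basis $e_0,\p_r,e_+,\tilde e$, where $\tilde e=e_--\frac12\theta e_+$. The dual basis is $\p_r,e_0,\tilde e,e_+$. The field $\p_r$ is central, and
$$
[e_0,e_+]=2e_+,\qquad [e_0,\tilde e]=-2\tilde e-2\theta e_+,\qquad [e_+,\tilde e]=e_0 .
$$
The second term of the formula equals $4(\omega^0)^2$, and the third equals $-\frac12dr^2$. So the Ricci tensor of $g_z$ is $-4\,\omega^+\omega^--\frac12dr^2$, and
$$
S|_{TM}=4\,\omega^0dr-\tfrac12dr^2+2\theta(z)\,(\omega^-)^2 .
$$
Thus $S$ has rank $5$ where $\theta(z)\neq0$ and rank $4$ where $\theta(z)=0$. Both sets are non-empty and $X$ is connected, so $g$ is not locally homogeneous.
\eproof

\section{Remarks on dimension four}

By \cite{D1} and Theorem \ref{main}, the conjecture is true for $n\leq3$ and false for $n\geq5$. Our construction needs the four coordinates $z,t,u,v$, and at least one more to make the shear $t\mapsto t+z$ an isometry. So it gives no metric in dimension four, and that case remains open. The extra coordinate is not needed if we ask only for a connection with a parallel volume form.

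\begin{proposition}
There is a compact complex manifold of dimension four with a torsion-free holomorphic affine connection which preserves a holomorphic volume form and is not locally homogeneous.
\end{proposition}

\bproof
Take $d=1$ and let $\Delta$ act on $\C^2\times\C^2/\Lambda$ by
$$\delta(z,t,u,v)=(\delta(z,t),\ \chi(\delta)u,\ \chi(\delta)^{-1}v).$$
The quotient is compact. The standard flat connection $\nabla^0$, the field $\p_t$ and the form $dz\wedge dt\wedge du\wedge dv$ descend to it. By Proposition \ref{flat}, so does
$$\nabla=\nabla^0+H\,du\otimes du\otimes\p_t,$$
where $H$ is given by (\ref{H}) with $\theta\neq0$. The added tensor is symmetric and trace-free, so $\nabla$ is torsion-free and preserves the volume form. Its Ricci tensor is $\kappa H\,du^2$, which vanishes exactly over the zeros of $\theta$.
\eproof

\begin{remark}\rm
Each manifold in Theorems \ref{main}, \ref{ricciflat} and \ref{balanced} also carries a locally homogeneous metric, obtained by setting $\theta=0$. We do not know whether every compact complex manifold with a holomorphic Riemannian metric admits a locally homogeneous one.
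\end{remark}

\end{document}
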